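# Large-data global solutions of one-dimensional Hamiltonian quasilinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger equations on the line whose Hamiltonian is a positive quadratic form in $\Psi_x$, with coefficients depending on $\Psi$, plus a potential. We prove that a solution of regularity $H^s$, $s\ge2$, of any size, exists for as long as its values stay in a compact set on which the form is positive. We also prove a compactness theorem at the energy level. As consequences we obtain large global strong solutions and global finite-energy weak solutions of the standard quasilinear Schrödinger models, with zero or nonzero background, and of the Euler–Korteweg system with general capillarity. The orbital stability of quasilinear black solitons, known until a possible blow-up time, therefore holds for all time.

## 1. Introduction

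The two motivating equations, both posed for $x\in\mathbb R$, are
$$i\Psi_t+\Psi_{xx}+f(|\Psi|^2)\Psi+\kappa\Psi h'(|\Psi|^2)\,\partial_x^2h(|\Psi|^2)=0,\tag{QLS}$$
with $\kappa\in\mathbb R$ and real $f,h\in C^\infty([0,\infty))$, and the Euler–Korteweg system
$$\rho_t+(\rho v)_x=0,\qquad v_t+\big(\tfrac12v^2+F'(\rho)\big)_x=\big((K(\rho)\rho_x)_x-\tfrac12K'(\rho)\rho_x^2\big)_x.\tag{EK}$$

### Known results

For large data the existing theory is local in time. Kenig, Ponce and Vega [15] treated smooth localized data. Marzuola, Metcalfe and Tataru [17] reached $H^s$, $s>2$, for cubic equations. Benzoni-Gavage, Danchin and Descombes [4] solved (EK) locally in $H^s\times H^{s-1}$, $s>5/2$. Their continuation criterion requires $\rho_{xx},v_x\in L^1_tL^\infty_x$. The conservation laws often bound the $H^1$ norm [10, 20], but this is below all these local theories.

The known global results for genuinely quasilinear equations concern small data. See [7] for localized data, and [3] for (EK) in dimension at least three. The strongest result on the line is due to Ifrim and Tataru [13]. For conservative, phase-invariant cubic equations and data of size $\varepsilon\ll1$ in $H^s$, $s>1$, they obtain global solutions in the defocusing case and lifespan $\varepsilon^{-8}$ otherwise. Large solitons and nonzero backgrounds lie outside this theory.

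For (EK), global results are known in the semilinear cases $K\propto\rho^{-1}$ and $K\propto\rho^{-5}$ [1, 6]. For general $K$, even global weak solutions in one dimension are listed as open in [18].

Accordingly, the stability theorems for solitons in [5, 10], and Le Quiniou's theorem for black solitons [16], hold only until a possible blow-up time; see also [2].

### New results

Let $\Omega\subset\mathbb C=\mathbb R^2$ be open. Let $G$ be a smooth field of positive definite symmetric $2\times2$ matrices on $\Omega$, and let $W\in C^\infty(\Omega;\mathbb R)$. The Hamiltonian
$$H(\Psi)=\int_{\mathbb R} G(\Psi)\Psi_x\cdot\Psi_x+W(\Psi)\,dx$$
generates the equation $i\Psi_t=\delta H/\delta\bar\Psi$, that is,
$$i\Psi_t=-(G(\Psi)\Psi_x)_x+\tfrac12\nabla G(\Psi)[\Psi_x,\Psi_x]+\tfrac12\nabla W(\Psi).\tag{1}$$
Here $\nabla G[\xi,\xi]$ is the gradient of $z\mapsto G(z)\xi\cdot\xi$. No symmetry or defocusing condition is assumed.

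Let $Z^s=\{u\in L^\infty(\mathbb R):u_x\in H^{s-1}\}$, with its natural norm. On compact time intervals, solutions of (1) are required to take values in a compact subset of $\Omega$. A solution is *smooth* if it is continuous in time with values in every $Z^n$. We consider $t\ge0$, since $\bar\Psi(-t)$ solves an equation of the same form.

**Theorem 1.** *Let $s\ge2$, and let $\Psi_0\in Z^s$ take values in a compact subset of $\Omega$. Then (1) has a unique maximal solution $\Psi\in C([0,T^*);Z^s)$, which depends continuously on $H^s$ perturbations of $\Psi_0$. If $T^*<\infty$, then $\Psi([0,T^*)\times\mathbb R)$ is not contained in any compact subset of $\Omega$.*

*If on $[0,T]$ the solution takes values in a compact set $\mathcal K\subset\Omega$ and $\|\Psi_x\|_2\le M$, then*
$$\|\Psi_{xx}(t)\|_2\le Ce^{Ct}\big(1+\|\Psi_{xx}(0)\|_2\big),\qquad 0\le t\le T,$$
*where $C$ depends only on $G,W,\mathcal K,M$.*

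**Theorem 2.** *Let $\Psi^n$ be smooth solutions of (1) on $[0,T]$, with values in one compact subset of $\Omega$ and with $\Psi^n_x(0)$ bounded in $L^2$. Along a subsequence, $\Psi^n\to\Psi$ locally uniformly and $\Psi^n_x\to\Psi_x$ strongly in $L^2([0,T]\times[-L,L])$ for every $L$. In particular, $\Psi$ solves (1) in distributions.*

For (QLS), put $D(r)=1+2\kappa r^2h'(r^2)^2$ and $F(\sigma)=\int_\sigma^{r_0^2}f$, where $r_0\ge0$ is the background amplitude. The energy is
$$H=\int|\Psi_x|^2+\tfrac\kappa2\big(\partial_xh(|\Psi|^2)\big)^2+F(|\Psi|^2).$$
For (EK), the energy is $H=\int\frac12\rho v^2+\frac12K(\rho)\rho_x^2+F(\rho)$.

**Corollary 3.** *In each of the following cases there is a unique global solution, continuous in time with the regularity of the data, if $s\ge2$. If $s=1$, there is a global weak solution with $H(t)\le H(0)$.*

**(a)** *(QLS) with $r_0>0$ and $f(r_0^2)=0$. Assume $D(r)>0$ and $F(r^2)\ge0$ on $[0,R)$, where $r_0<R\le\infty$. The data satisfy $\Psi_0\in Z^s$, $|\Psi_0|^2-r_0^2\in L^2$, $\sup|\Psi_0|<R$ and*
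$$H(\Psi_0)<4\int_{r_0}^R\sqrt{D(r)F(r^2)}\,dr.$$

**(b)** *(QLS) with $r_0=0$, $\kappa\ge0$ and any $\Psi_0\in H^s$. Assume $f_+(r^2)=o(\Theta(r)^2)$ as $r\to\infty$, where $f_+=\max(f,0)$ and $\Theta(r)=\int_0^r\tau\sqrt{D(\tau)}\,d\tau$.*

**(c)** *(QLS) with $r_0=0$, arbitrary $f,h,\kappa$, and any $\Psi_0\in H^s$ with sufficiently small $H^1$ norm.*

**(d)** *(EK) with $K>0$ and $F\ge0$ smooth on $(\rho_-,\rho_+)\subset(0,\infty)$, and $F(\rho_*)=0$ at a point $\rho_*$ of this interval. The data satisfy $(\rho_0-\rho_*,v_0)\in H^s\times H^{s-1}$, $\rho_-<\rho_0<\rho_+$ and*
$$H(\rho_0,v_0)<2\min_\pm\Big|\int_{\rho_*}^{\rho_\pm}\sqrt{2KF}\,d\rho\Big|.$$

The thresholds are often infinite. In (a) this is so for all three physical models in [16] when $\kappa\ge0$. In (d) it is so for $K=\rho^\beta$ and pressure $\rho^\gamma$, $\gamma>1$, when $-2-\gamma\le\beta\le-2$.

For the superfluid film equation ($h(\sigma)=\sigma$, $\kappa>0$), case (b) allows $f_+(\sigma)=o(\sigma^3)$, whereas blow-up occurs for $f(\sigma)=\sigma^4$ [10]. Theorem 1 shows that those blow-up solutions are unbounded in $L^\infty$.

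Next we recall [16, Theorem 1.2]. Assume $r_0>0$, $f(r_0^2)=0>f'(r_0^2)$, $F>0$ on $[0,r_0^2)$ and $D>0$ on $[0,r_0]$. Then (QLS) has a black soliton $\phi$, with $|\phi|\le r_0$. Assume also that the momentum of the branch of travelling waves through $\phi$ has negative derivative at speed zero. Put
$$d_{\mathcal X}(u,v)^2=\|u_x-v_x\|_2^2+\||u|-|v|\|_2^2+|u(0)-v(0)|^2.$$
For $\Psi_0\in\phi+H^s$ with $d_{\mathcal X}(\Psi_0,\phi)$ small, that theorem gives
$$\inf_{z,\vartheta}d_{\mathcal X}\big(\Psi(t),e^{i\vartheta}\phi(\cdot-z)\big)\le C\,d_{\mathcal X}(\Psi_0,\phi)^{1/8}\qquad\text{for }t<T^*.$$

**Corollary 4.** *In this situation, for every $s\ge2$ and either sign of $\kappa$, we have $T^*=\infty$.*

Only Corollary 4 uses [16]. We do not prove uniqueness of the finite-energy solutions, or the dispersive decay obtained for small data in [13].

### Method

Let $m=G(\Psi)\Psi_x\cdot\Psi_x$, $N\approx1+\|\Psi_{xx}\|_2$ and $Y=1+\|m_x\|_2$. We construct a modified energy $\mathcal E$ of size $N^2$ and an interaction functional $I=O(N)$ such that
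$$|\mathcal E'|\lesssim NY^{4/3}+N^2,\qquad I'\ge cY^2-CN^{3/2}.$$
The first inequality holds because every resonant top-order quartic term contains a factor $m_x$. The exponents match exactly, so that $\mathcal E^{3/4}-I$ satisfies a linear differential inequality, with no smallness assumption. Theorem 2 comes from a local smoothing identity for the symplectic area between an arc of the curve $x\mapsto\Psi(t,x)$ and its chord.

We use Hasimoto's moving frame as in [9], modified energies [12], weighted higher energies as in [4], and a flattening of the metric as in [8, 13]. Interaction Morawetz functionals go back to [11]. They were developed on the line in [19], and for small quasilinear waves in [13].

## 2. Reduction and moving frame

Fix a compact set $\mathcal K\subset\Omega$. Modify $G$ and $W$ outside a neighbourhood of $\mathcal K$ so that they are defined on $\mathbb C$ and $G$ is the identity near infinity. Regard $G$ as a Riemannian metric, with covariant derivative $\nabla_x$. Then (1) reads
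$$\Psi_t=iG\nabla_x\Psi_x-\tfrac i2\nabla W.$$
Moreover $iG=\sqrt{\det G}\,J$, where $J$ is rotation by a right angle in the metric $G$.

By the uniformization theorem, there is a smooth orientation-preserving global coordinate $u\in\mathbb C$ in which the metric is $g(u)|du|^2$. With Wirtinger derivatives $\partial,\bar\partial$ in $u$, the equation becomes
$$u_t=ia(u)\big(u_{xx}+\Gamma(u)u_x^2\big)+X(u),\qquad \Gamma=\partial\log g,\quad a,g>0.\tag{2}$$
After a second modification away from the image of $\mathcal K$, the smooth functions $a,g,X$ are constant outside a compact set. We shall prove that (2) is globally well posed in $Z^s$ for $s\ge2$.

Given a smooth solution, define
$$\theta=\int_0^x\operatorname{Im}(\Gamma u_x),\quad E=\sqrt g\,e^{i\theta},\quad A=\operatorname{Im}(\Gamma u_t)-\theta_t,\quad q=Eu_x,\quad p=Eu_t.$$
Then $E_x=\Gamma u_xE$ and $E_t=(\Gamma u_t-iA)E$. Therefore
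$$q_t+iAq=p_x,\qquad p=iaq_x+\chi,\qquad A_x=k\operatorname{Im}(\bar qp),\tag{3}$$
where $\chi=EX(u)$, and $k=2g^{-1}\bar\partial\Gamma$ is real.

A *coefficient of charge $n$* is a function $\gamma=\gamma_0(u)e^{in\theta}$, where $\gamma_0$ and all its derivatives are bounded. The functions $q,p$ and their $x$-derivatives have charge $1$. Charges add in products and change sign under conjugation.

On quantities of charge $n$, set $\mathcal D=\partial_t+inA$. This operator obeys the Leibniz rule, and $\mathcal D\partial_x=\partial_x\mathcal D-inA_x$. All densities below have charge zero, so $\mathcal D=\partial_t$ on them. The chain rule gives
$$\gamma_x=\gamma_+q+\gamma_-\bar q,\qquad \mathcal D\gamma=\gamma_+p+\gamma_-\bar p,$$
with the coefficients
$$\gamma_+=E^{-1}e^{in\theta}\big(\partial\gamma_0+\tfrac n2\Gamma\gamma_0\big),\qquad \gamma_-=\bar E^{-1}e^{in\theta}\big(\bar\partial\gamma_0-\tfrac n2\bar\Gamma\gamma_0\big).$$
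Put $b=a_+$, which has charge $-1$. These formulas give
$$a_x=bq+\bar b\bar q,\qquad b_-=g^{-1}\partial\bar\partial a\in\mathbb R.\tag{4}$$

Finally, write
$$w=q_x,\qquad m=|q|^2,\qquad P=\operatorname{Im}(\bar qw),\qquad\text{so that}\quad \bar qw=\tfrac12m_x+iP.$$
By (3), $A_x=\frac12kam_x+O(|q|)$. Hence
$$\begin{aligned}
\mathcal Dq&=i(aw)_x+O(|q|),\\
\mathcal Dw&=i(aw)_{xx}+O\big(|q||m_x|+|w|+|q|^2\big),\\
\mathcal D\gamma&=ia(\gamma_+w-\gamma_-\bar w)+O(1),
\end{aligned}\tag{5}$$
and
$$m_t+(2aP)_x=O(m).\tag{6}$$

In particular, $\|q(t)\|_2\le e^{Ct}\|q(0)\|_2$. Thus $u_t=(iau_x)_x+O(1+|u_x|^2)$ is bounded in $H^{-1}+L^\infty$ on bounded time intervals. By interpolation, $u$ is bounded and uniformly Hölder continuous on $[0,T]\times\mathbb R$, with bounds depending only on $T$ and $\|u(0)\|_{Z^1}$.

## 3. The $H^2$ bound

Set $N=1+\|w\|_2$ and $Y=1+\|m_x\|_2$.

**Proposition 5.** *If $u$ is a smooth solution of (2) with $\|q\|_2\le M$ on $[0,T]$, then $N(t)\le Ce^{Ct}N(0)$ on $[0,T]$. The constant $C$ depends only on $M$ and the equation.*

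All constants in this section have this dependence. Since $\|m\|_\infty^{3/2}\lesssim\int m^{1/2}|m_x|$ and $\|m\|_\infty\lesssim\int|q||w|$, we have
$$\|q\|_\infty\lesssim Y^{1/3},\qquad \|q\|_\infty\lesssim N^{1/2}.\tag{7}$$

**Lemma 6.** *Let $\eta=(2ab_+-b^2)/(3a)$ and*
$$\mathcal E=\int a|w|^2+\operatorname{Re}\big(bq^2\bar w+\eta q^3\bar q\big).$$
*Then $\mathcal E=\int a|w|^2+O(N^{3/2})$ and $|\mathcal E'|\lesssim NY^{4/3}+N^2$.*

*Proof.* The first claim follows from (7). Write $\equiv$ for equality up to $O(\mathcal R)$, where
$$\mathcal R=\int|q||w||m_x|+|q|^4|w|+|w|^2+|q|^4.$$
By (7), $\mathcal R\lesssim NY^{4/3}+N^2$. It therefore suffices to show $\mathcal E'\equiv0$.

*The quadratic term.* Since $\operatorname{Re}\int ia\bar w(aw)_{xx}=0$, (5) gives
$$\frac d{dt}\int a|w|^2\equiv\int a_t|w|^2\equiv\operatorname{Re}\int2iab\,w^2\bar w.\tag{8}$$

*The cubic term.* Use (5) and integrate by parts twice in the term containing $\mathcal D\bar w$:
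$$\frac d{dt}\int bq^2\bar w\equiv\int ia(b_+w-b_-\bar w)q^2\bar w+2ibq(aw)_x\bar w-ia(bq^2)_{xx}\bar w.$$
Here
$$(bq^2)_{xx}=(b_+w+b_-\bar w)q^2+4b_xqw+2bw^2+2bqw_x+O(|q|^4).$$
The terms containing $w_x$ cancel. Substituting for $a_x$ and $b_x$ leaves
$$\int-2iab\,w^2\bar w+i(2b^2-4ab_+)q^2|w|^2+i(2|b|^2-4ab_-)m|w|^2-2iab_-(q\bar w)^2.$$
By (4), the third term is purely imaginary. The real part of the fourth is $-2ab_-m_xP$, which contributes $O(\mathcal R)$. Thus
$$\frac d{dt}\operatorname{Re}\int bq^2\bar w\equiv\operatorname{Re}\int-2iab\,w^2\bar w-6ia\eta\,q^2|w|^2.\tag{9}$$

*The quartic term.* Derivatives falling on $\eta$ contribute $O(\mathcal R)$, so
$$\frac d{dt}\int\eta q^3\bar q\equiv\int-3ia\eta\,(q^2\bar q)_xw+ia\eta\,(q^3)_x\bar w=-6i\int a\eta\,mw^2.$$
Since $mw^2=qwm_x-q^2|w|^2$, the right side is $\equiv6i\int a\eta\,q^2|w|^2$. Its real part cancels the sum of (8) and (9). ∎

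**Lemma 7.** *Let $\alpha=\sqrt a$ and $\sigma=\alpha_+$. Define*
$$\Pi=\alpha P+m\operatorname{Im}(\sigma q),\qquad I=\iint_{x'<x}m(x')\,\Pi(x)\,dx'\,dx.$$
*Then $|I|\lesssim N$, and $I'\ge cY^2-CN^{3/2}$ for some $c>0$.*

*Proof.* By (7), $\|\Pi\|_1\lesssim N$, which bounds $I$. Put $\varrho=|q|^3|w|+|q||w|+|q|^3$, so that $\int\varrho\lesssim NY^{2/3}$. We first show that
$$\Pi_t+\mathcal F_x=O(\varrho),\qquad \mathcal F=2\alpha^3|w|^2-\tfrac12\alpha^3m_{xx}-3am\operatorname{Re}(\sigma w).\tag{10}$$

By (5), up to $O(\varrho)$,
$$P_t=\operatorname{Re}\big(\bar q(aw)_{xx}-\bar w(aw)_x\big)=\tfrac12(am_x)_{xx}-2(a|w|^2)_x-a_x|w|^2.$$
After multiplication by $\alpha$, the last two terms become $-2(\alpha^3|w|^2)_x$. The first becomes
$$\tfrac12\alpha(am_x)_{xx}=\partial_x\big(\tfrac12\alpha^3m_{xx}+\tfrac12a\alpha_xm_x\big)+\tfrac12a\alpha_{xx}m_x.$$
We have
$$\alpha_x=2\operatorname{Re}(\sigma q),\qquad \alpha_{xx}=2\operatorname{Re}(\sigma w)+O(m),\qquad \alpha_t=-2a\operatorname{Im}(\sigma w)+O(1).$$
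Consequently $\frac12a\alpha_{xx}m_x+\alpha_tP=2a\operatorname{Re}(\sigma\bar qw^2)+O(\varrho)$, and
$$(\alpha P)_t=\partial_x\big(\tfrac12\alpha^3m_{xx}+am_x\operatorname{Re}(\sigma q)-2\alpha^3|w|^2\big)+2a\operatorname{Re}(\sigma\bar qw^2)+O(\varrho).$$
On the other hand,
$$\begin{aligned}
(\sigma q^2\bar q)_t&=2i\sigma m(aw)_x-i\sigma q^2(a\bar w)_x+O(\varrho)\\
&=\partial_x\big(ia\sigma(2mw-q^2\bar w)\big)-2ia\sigma\bar qw^2+O(\varrho).
\end{aligned}$$
Take the imaginary part, use $2mw-q^2\bar w=3mw-qm_x$, and add. This proves (10).

By (6), $\partial_t\int_{-\infty}^xm=-2aP+O(1)$. Therefore
$$I'=\int(m\mathcal F-2aP\Pi)+O(NY^{2/3}).$$
The identities
$$m|w|^2=\tfrac14m_x^2+P^2,\qquad P\operatorname{Im}(\sigma q)=\tfrac12m_x\operatorname{Re}(\sigma q)-m\operatorname{Re}(\sigma w)$$
give
$$m\mathcal F-2aP\Pi=\tfrac12\alpha^3(m_x^2-mm_{xx})-am^2\operatorname{Re}(\sigma q_x)-amm_x\operatorname{Re}(\sigma q).$$
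Integrating by parts in the terms containing $m_{xx}$ and $q_x$, we obtain
$$I'=\int\alpha^3m_x^2+O\Big(\int|q|^3|m_x|+|q|^6\Big)+O(NY^{2/3}).$$
The first error is $O(Y^{5/3})$ by (7). Young's inequality, in particular $NY^{2/3}\le\varepsilon Y^2+C_\varepsilon N^{3/2}$, completes the proof. ∎

*Proof of Proposition 5.* For large $C_0$, we have $\mathcal E+C_0\approx N^2$ and
$$\mathcal G:=(\mathcal E+C_0)^{3/4}-I\approx N^{3/2}.$$
The two lemmas and Young's inequality give
$$\mathcal G'\le CN^{1/2}Y^{4/3}+CN^{3/2}-cY^2\lesssim N^{3/2}\lesssim\mathcal G.$$
Apply Gronwall's lemma. ∎

## 4. Global smooth solutions

Write $q_j=\partial_x^jq$. A *monomial* is a coefficient times a product of factors $q_j$ or $\bar q_j$. Its *degree* is the number of factors, and its *order* is the sum of their indices.

By the Gagliardo–Nirenberg inequalities, a monomial of degree at least one and order at most $n$ has $L^2$ norm at most $C(\|q\|_\infty)\|q\|_{H^n}$. In particular, $\|q\|_{H^n}$ and $\|u_x\|_{H^n}$ are comparable, with constants depending on $\|u_x\|_\infty$.

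**Lemma 8.** *If $u_0\in\bigcap_nZ^n$, then (2) has a smooth solution on an interval whose length depends only on $\|u_0\|_{Z^3}$. Smooth solutions satisfy*
$$\frac d{dt}\int a^n|q_n|^2\le C_n(\|q\|_{W^{1,\infty}})\,\|q\|_{H^n}^2,\qquad n\ge0.\tag{11}$$

*Proof.* Replace $ia$ in (2) by $(i+\varepsilon)a$, where $0\le\varepsilon\le1$. Then (3) holds with $p=(i+\varepsilon)aq_1+\chi$. Differentiating gives
$$\mathcal Dq_n=(i+\varepsilon)\Big[a^{-n}(a^{n+1}q_{n+1})_x+\sum_{j=2}^{n+1}\binom{n+1}j\,2\operatorname{Re}(bq_{j-1})\,q_{n+2-j}\Big]+R_n,\tag{12}$$
where $R_n$ is a sum of monomials of degree at least one and order at most $n$. The displayed sum is $O(\|q_1\|_\infty\|q\|_{H^n})$ in $L^2$. The first term contributes $-2\varepsilon\int a^{n+1}|q_{n+1}|^2\le0$ to the left side of (11). Since $|a_t|\lesssim1+|q_1|$, (11) follows uniformly in $\varepsilon$.

The same calculation applies when $u$ is periodic, because densities of charge zero are then periodic. The constants are uniform for periods at least one.

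Multiply $u_0$ by a cutoff $\zeta(x/L)$ with $\zeta=1$ near $0$, extend it periodically, and take $\varepsilon=1/L$. The Sobolev norms of the derivative over one period are bounded uniformly in $L\ge1$. The regularized equation is a strongly parabolic system on a circle. It has a smooth local solution, which continues while its Sobolev norms remain bounded [21, Ch. 15].

Estimate (11) for $n\le2$ gives a uniform time interval. On that interval, (11) bounds all higher norms uniformly in $L$. The Arzelà–Ascoli theorem gives a smooth solution of (2) as $L\to\infty$. ∎

**Lemma 9.** *If a smooth solution satisfies $\|q\|_{H^1}\le B$ on $[0,T]$, then $\|q_2(t)\|_2\le C(B,T)(1+\|q_2(0)\|_2)$ on $[0,T]$.*

*Proof.* The integral of any monomial of degree at least two and order at most four is $O_B(1+\|q_2\|_2^2)$. To see this, integrate by parts until all indices are at most two, and use $\|q_1\|_4^2\lesssim\|q\|_\infty\|q_2\|_2$. Write $\equiv$ for equality modulo such integrals.

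Using (12) with $\varepsilon=0$ and the formula for $a_t$, we find
$$\frac d{dt}\int a^2|q_2|^2\equiv\operatorname{Re}\int ia^2b\,\big(6q_1|q_2|^2-2q_2^2\bar q_1\big).$$
If $j+k+l=3$ and $\gamma$ is a coefficient of charge $-1$, then
$$\begin{aligned}
\frac d{dt}\int\gamma q_jq_k\bar q_l&\equiv\int ia\gamma\big(q_{j+2}q_k\bar q_l+q_jq_{k+2}\bar q_l-q_jq_k\bar q_{l+2}\big)\\
&\equiv-2i\int a\gamma\,q_{j+1}q_{k+1}\bar q_l.
\end{aligned}$$
Hence
$$\frac d{dt}\int a^2|q_2|^2+\operatorname{Re}\big(ab\,(3qq_1\bar q_2-q_1^2\bar q_1)\big)\equiv0.$$
The cubic correction is $O_B(1+\|q_2\|_2)$, so Gronwall's lemma applies. ∎

Together, (6), Proposition 5 and Lemmas 8 and 9 show that smooth data give global smooth solutions of (2). They also give
$$\sup_{[0,T]}\|u_x\|_{H^{n-1}}\le C\big(1+\|u_x(0)\|_{H^{n-1}}\big).\tag{13}$$
Besides $T$ and $n$, the constant depends only on $\|u_0\|_{Z^2}$ if $n\le3$, and only on $\|u_0\|_{Z^3}$ if $n\ge4$.

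## 5. Uniqueness and proof of Theorem 1

**Lemma 10.** *Let $u^\pm$ solve (2) on $[0,T]$, with $\|u^\pm(t)\|_{Z^2}\le B$ and $u^+(0)-u^-(0)\in L^2$. Then*
$$\|u^+(t)-u^-(t)\|_2\le C(B,T)\,\|u^+(0)-u^-(0)\|_2.$$

*Proof.* Write $u^\pm=c\pm d$. The equation bounds $|d_t|$ by $C|d|$ plus a function in $L^\infty_tL^2_x$. Thus $d\in L^\infty_tH^2$ and $d_t\in L^\infty_tL^2$. Put $\delta=\|d\|_2$. Interpolation gives
$$\|d\|_\infty^2+\|d_x\|_2^2\lesssim\delta.$$

Evaluate coefficients at $c$, and write $a'=\partial a(c)$. Taylor expansion yields
$$\begin{aligned}
d_t&=ia(d_{xx}+2\Gamma c_xd_x)+2i\operatorname{Re}(a'd)\,c_{xx}+O_{L^2}(\delta),\\
c_t&=iac_{xx}+r_1+r_2.
\end{aligned}$$
Here $r_1$ is the average of $ia\Gamma u_x^2+X$ over the two solutions, so $\|r_1\|_{Z^1}\lesssim1$. The remainder satisfies $|r_2|\lesssim|d|(|c_{xx}|+|d_{xx}|)$.

Let $\omega=g/a$. Up to $O(\delta^2)$, the three contributions to $\frac d{dt}\int\omega|d|^2$ are
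$$\begin{aligned}
\int\omega_t|d|^2&=-2\int\big(g\operatorname{Im}(\Gamma c_{xx})+\omega\operatorname{Re}(ia'c_{xx})\big)|d|^2,\\
2\operatorname{Re}\int ig\bar d\,(d_{xx}+2\Gamma c_xd_x)&=2\int g\operatorname{Im}(\Gamma c_{xx})|d|^2,\\
4\operatorname{Re}\int i\omega\bar d\operatorname{Re}(a'd)\,c_{xx}&=2\int\omega\operatorname{Re}(ia'c_{xx})|d|^2-2\operatorname{Re}\int i\omega a'd^2\bar c_{xx}.
\end{aligned}$$
The second line uses $g(d_{xx}+2\Gamma c_xd_x)=(gd_x)_x+2ig\operatorname{Im}(\Gamma c_x)d_x$. Adding,
$$\frac d{dt}\int\omega|d|^2=-2\operatorname{Re}\int i\omega a'd^2\bar c_{xx}+O(\delta^2).\tag{14}$$

To cancel the remaining term, let $z=(L+\partial_x)^{-1}d$ and $\gamma=-\omega a'/a$. Then
$$\Big|\int\gamma z^2\bar c_{xx}\Big|\lesssim\|z\|_\infty\|z\|_2\lesssim L^{-3/2}\delta^2.$$
Fix $L$ so large that this is at most $\frac12\int\omega|d|^2$. We have $\|z\|_{H^1}\lesssim\delta$ and
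$$(L+\partial_x)(z_t-iaz_{xx})=d_t-iad_{xx}-ia_xz_{xx}.$$
The right side is $O(\delta)$ in $H^{-1}$, because $L^1\subset H^{-1}$ and $H^1\cdot H^{-1}\subset H^{-1}$. Hence $z_t=iaz_{xx}+O_{L^2}(\delta)$.

Mollification in $x$ justifies the product rule
$$\frac d{dt}\int\gamma z^2\bar c_{xx}=\int(\gamma_tz^2+2\gamma zz_t)\bar c_{xx}+(\gamma z^2)_{xx}\bar c_t.$$
The $\gamma_t$ term is $O(\delta^2)$. So is the contribution of $r_1$, after one integration by parts. Since $z_x=d-Lz$,
$$(\gamma z^2)_{xx}=2\gamma zz_{xx}+2\gamma d^2+O_{L^2}(\delta^2).$$
The contribution of $r_2$ is therefore at most $C\delta(\|d_x\|_2+\|d\|_\infty+\delta)\|d\|_\infty\lesssim\delta^2$. The two terms containing $zz_{xx}\bar c_{xx}$ cancel, leaving
$$\frac d{dt}\int\gamma z^2\bar c_{xx}=2i\int\omega a'd^2\bar c_{xx}+O(\delta^2).$$
Add the real part to (14) and apply Gronwall's lemma. ∎

*Proof of Theorem 1.* We first solve (2) for $u_0\in Z^s$, using the frequency envelope argument described in [14].

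Let $n$ be the least integer greater than $s$, and put $\nu=n-s\in(0,1]$. For $j\ge0$, let $u^j$ be the global smooth solution whose datum $u_0^j$ is the Littlewood–Paley truncation of $u_0$ to frequencies $\lesssim2^j$. The sequence
$$e_j=2^{-\nu j}+\sum_{l\ge0}2^{-\nu|j-l|}\|u_0^{l+1}-u_0^l\|_{H^s}$$
belongs to $\ell^2$. On any interval $[0,T]$, Lemma 10 and (13) give
$$\|u^{j+1}-u^j\|_2\lesssim2^{-sj}e_j,\qquad \|u^{j+1}-u^j\|_{H^n}\lesssim2^{\nu j}e_j.$$
The part of $u^{j+1}-u^j$ at frequency $2^l$ thus has $H^s$ norm $O(2^{-\nu|j-l|}e_j)$. By Young's convolution inequality, $u^j$ converges to a solution $u\in C([0,T];Z^s)$, and
$$\sup_{[0,T]}\|u-u^J\|_{H^s}^2\lesssim\sum_{j\ge J}e_j^2.$$

Uniqueness follows from Lemma 10. Along a sequence of data converging in $u_0+H^s$, the sequences $(e_j)$ converge in $\ell^2$, so these tails are uniformly small. For fixed $J$, the approximations $u^J$ converge in $H^s$, by interpolation between Lemma 10 and (13). This proves continuous dependence. The estimate of Proposition 5 passes to the limit.

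Return to (1). For each compact $\mathcal K\subset\Omega$, the global solution of the corresponding equation (2) solves (1) while it stays in a fixed neighbourhood of $\mathcal K$. By uniqueness, these solutions patch together to a maximal solution.

Suppose $T^*<\infty$ and the maximal solution stays in some $\mathcal K$. It then agrees with the corresponding global solution of (2). That solution is continuous in $L^\infty$, so it solves (1) beyond $T^*$, a contradiction.

Finally, $N\approx1+\|\Psi_{xx}\|_2$, with constants depending on $\mathcal K$ and $M$. This gives the stated bound. ∎

## 6. Proof of Theorem 2

It suffices to consider smooth solutions of (2) on $[0,T]$ with data bounded in $Z^1$. By Section 2, they are bounded in $L^\infty_tZ^1$ and equicontinuous. All constants below are uniform over this family. Put
$$\alpha=\sqrt a,\quad\omega=g/a,\quad\Lambda=\alpha\omega,\qquad \ell=\partial\log\alpha,\quad\beta=\partial\log\omega,\quad\lambda=\partial\log\Lambda.$$
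Then $\lambda=\beta+\ell$ and $\Gamma=\lambda+\ell$.

**Step 1: flattening.** Define $y(t,x)$ by $y_x=1/\alpha(u)$ and $\int_0^1y\,dx=0$. This change of variable is uniformly bi-Lipschitz in $x$. By (2),
$$y_{xt}=2\alpha\operatorname{Im}(\ell u_{xx})+O(1+|u_x|^2).$$
Hence $V=y_t-2\alpha\operatorname{Im}(\ell u_x)$ satisfies $|V_x|\lesssim1+|u_x|^2$. By the normalization of $y$, $V$ is uniformly bounded on bounded intervals. Since $au_{xx}=u_{yy}-2\operatorname{Re}(\ell u_y)u_y$, the equation in the coordinates $(t,y)$ is
$$u_t=U+X(u)-Vu_y,\qquad U=i\big(u_{yy}+\Gamma u_y^2-2\bar\ell\,|u_y|^2\big).\tag{15}$$
Because $\Gamma-2\ell=\beta$,
$$\omega(u)\operatorname{Im}(\bar Uu_y)=-\tfrac12\big(\omega(u)|u_y|^2\big)_y.\tag{16}$$

**Step 2: the area functional.** In this section $h\in(0,1]$ is a length, and $M_h$ denotes averaging over $[y-h,y+h]$. Write $u(y\pm h)=c\pm d$, so that $d=hM_hu_y$. Coefficients without an argument are now evaluated at $c$. Set
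$$S=|c_y|^2+|d_y|^2,\qquad \epsilon_h(t)=h^{1/2}+h^{-1/2}\sup_{|y-y'|\le2h}|u(t,y)-u(t,y')|.$$
Note that $\epsilon_h\lesssim1$.

Close the arc $u([y-h,y+h])$ by its chord. Let $\mathcal A(y)$ be the integral around this loop of a primitive of the form $\omega(u)\,du_1\wedge du_2$. The loop has diameter $O(h^{1/2}\epsilon_h)$ and length $O(hM_h|u_y|)=O(h^{1/2})$. Its area is bounded by a constant times their product. Therefore
$$|\mathcal A|+|d|^2\lesssim h\epsilon_h,\qquad \int\big(|\mathcal A|+|d|^2\big)dy\lesssim h^2.\tag{17}$$

Under a variation $\dot u$ of $u$, the area changes by
$$\dot{\mathcal A}=\int_{y-h}^{y+h}\omega(u)\operatorname{Im}(\bar{\dot u}\,u_y)+\int_{-1}^1\omega(c+\tau d)\operatorname{Im}\big(\bar d(\dot c+\tau\dot d)\big)d\tau.\tag{18}$$
The second integral equals
$$2\omega\operatorname{Im}(\bar d\dot c)+\tfrac43\omega\operatorname{Re}(\beta d)\operatorname{Im}(\bar d\dot d)\tag{19}$$
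plus a remainder linear in $(\dot c,\dot d)$, whose smooth coefficients vanish to third order at $d=0$. Taking $\dot u=u_y$ gives $\mathcal A_y=2\omega\operatorname{Im}(\bar dc_y)+O(|d|^2S^{1/2})$.

Define
$$\mathcal B=\alpha\mathcal A+\Lambda\operatorname{Im}\big((\Gamma-\tfrac13\beta)\,d^2\bar d\big),\qquad e=\Lambda(u)|u_y|^2.$$
Call a function *negligible* if its integral against each $\psi\in C_c^\infty(\mathbb R)$ is $O_\psi(h\epsilon_h)$. Write $\equiv$ for equality modulo negligible functions. We claim that
$$\mathcal B_t\equiv\partial_y\big(2\Lambda\operatorname{Re}(\bar dc_y)-2hM_he\big).\tag{20}$$

**Step 3: proof of (20).** By (17), terms of size $(|\mathcal A|+|d|^2)(1+S+|u_y|^2)$ are negligible, and so are their $y$-derivatives. The variation $\dot{\mathcal B}$ is linear in $\dot u$, so we treat the three terms of (15) separately.

For $\dot u=X(u)$, freeze $\omega$ and $X$ at $c$ in (18). The two integrals then cancel. The error is $O(h\epsilon_h)$, as are the other terms of $\dot{\mathcal B}$.

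For $\dot u=Vu_y$, the first integral in (18) vanishes, and
$$\dot{\mathcal B}=V\mathcal B_y+O\Big(h^{1/2}\epsilon_h\,S^{1/2}\int_{y-h}^{y+h}(1+|u_y|^2)\Big).$$
The first term is negligible after integration by parts. The second is negligible by Cauchy–Schwarz, since $\|\mathbf 1_{[-h,h]}*|u_y|^2\|_2\lesssim h^{1/2}$.

For $\dot u=U$, we have
$$\dot c=i\big(c_{yy}+\Gamma(c_y^2+d_y^2)-2\bar\ell S\big)+O(|d|S),\qquad \dot d=id_{yy}+O(S).$$
One integration by parts shows that terms linear in $(\dot c,\dot d)$ with coefficients vanishing to third order in $d$ are negligible. Five terms remain. We evaluate them using
$$2\operatorname{Re}\xi\operatorname{Re}\xi'=\operatorname{Re}(\xi\bar\xi'+\xi\xi'),\qquad 2\operatorname{Im}\xi\operatorname{Im}\xi'=\operatorname{Re}(\xi\bar\xi'-\xi\xi'),$$
and the notation $[e]=e(y+h)-e(y-h)$.

(i) By (16), the arc integral in $\alpha\dot{\mathcal A}$ is
$$-\tfrac12\alpha\,[\omega(u)|u_y|^2]\equiv-\tfrac12[e]+2\Lambda\operatorname{Re}(\ell d)S.$$

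(ii) For the first term of (19), use $\Lambda_y=2\Lambda\operatorname{Re}(\lambda c_y)$ and
$$-2\Lambda\operatorname{Re}(\bar d_yc_y)=-\tfrac12\Lambda\,[|u_y|^2]\equiv-\tfrac12[e]+2\Lambda\operatorname{Re}(\lambda d)S.$$
This gives
$$\begin{aligned}
2\Lambda\operatorname{Im}(\bar d\dot c)\equiv{}&\partial_y\big(2\Lambda\operatorname{Re}(\bar dc_y)\big)-\tfrac12[e]\\
&+2\Lambda\operatorname{Re}\big(\lambda d|d_y|^2+\ell\bar dc_y^2+\Gamma\bar dd_y^2-2\ell dS\big).
\end{aligned}$$

(iii) The second term of (19) gives
$$\tfrac43\Lambda\operatorname{Re}(\beta d)\operatorname{Re}(\bar dd_{yy})\equiv-2\Lambda\operatorname{Re}\big(\beta d|d_y|^2+\tfrac13\beta\bar dd_y^2\big).$$

(iv) The variation of $\alpha(c)$ gives
$$-2\alpha\operatorname{Im}(\ell c_{yy})\mathcal A\equiv2\alpha\operatorname{Im}(\ell c_y)\mathcal A_y\equiv2\Lambda\operatorname{Re}\big(\ell d|c_y|^2-\ell\bar dc_y^2\big).$$

(v) The cubic correction in $\mathcal B$ gives
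$$\Lambda\operatorname{Re}\big((\Gamma-\tfrac13\beta)(2|d|^2d_{yy}-d^2\bar d_{yy})\big)\equiv-2\Lambda\operatorname{Re}\big((\Gamma-\tfrac13\beta)\bar dd_y^2\big).$$

Since $\lambda-\beta=\ell$, all the cubic terms in (i)–(v) cancel. As $[e]=\partial_y(2hM_he)$, this proves (20).

**Step 4: compactness.** Test (20) against $\psi\in C_c^\infty$ and divide by $2h$. The weight $\psi'\Lambda(u)$ is uniformly $\frac12$-Hölder continuous. Replacing $\Lambda(c)$ by $\Lambda(u)$, or shifting the weight by at most $2h$, therefore costs $O_\psi(h^{1/2})$. We obtain
$$\frac1{2h}\frac d{dt}\int\psi\mathcal B=\int\psi'\Lambda(u)\operatorname{Re}\big(\bar u_y(u_y-M_{2h}u_y)\big)+O_\psi(\epsilon_h).\tag{21}$$
By (17), $h^{-1}\int\psi\mathcal B=O_\psi(h)$. Jensen's inequality gives
$$2\operatorname{Re}\big(\bar u_y(u_y-M_{2h}u_y)\big)\ge|u_y-M_{2h}u_y|^2+|u_y|^2-M_{2h}(|u_y|^2).$$
Against a $\frac12$-Hölder weight, the last two terms together contribute $O(h^{1/2})$.

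Fix $0\le\zeta\in C_c^\infty$. For $R>1$, choose $\psi\in C_c^\infty$ with $\psi'(y)=\zeta(y)-R^{-1}\zeta(y/R)$. Integrating (21) in time yields
$$\int_0^T\!\!\int\zeta\,|u_y-M_{2h}u_y|^2\,dy\,dt\le\frac CR+C_R\int_0^T\epsilon_h\,dt.\tag{22}$$

Let $P_l$ be the homogeneous Littlewood–Paley projections. Bernstein's inequality gives
$$\epsilon_{2^{-j}}\lesssim2^{-j/2}+\sum_{l\in\mathbb Z}2^{-|j-l|/2}\|P_lu_y\|_2.$$
Hence $\sum_{j\ge0}\epsilon_{2^{-j}}^2\lesssim1$ at each time. For every solution and every $J$, there is thus some $j\le J$ with $\int_0^T\epsilon_{2^{-j}}\,dt\lesssim J^{-1/2}$.

Choose first $R$ and then $J$ large in (22), and return to the variable $x$. We have $u_x=u_y/\alpha(u)$, and the functions $M_{2h}u_y/\alpha(u)$ are bounded in $L^\infty_tH^1_x$ for $h\ge2^{-J}$. So for every $L$ and $\varepsilon>0$, all the functions $u_x$ lie within distance $\varepsilon$, in $L^2([0,T]\times[-L,L])$, of a bounded subset of $L^\infty_tH^1_x$. It follows that spatial mollifications of $u_x$ converge to $u_x$ in this local $L^2$ norm, uniformly over the family.

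Now take a locally uniformly convergent subsequence $u^n$. Each fixed mollification of $u^n_x$ converges locally uniformly. Therefore $u^n_x$ is Cauchy in $L^2([0,T]\times[-L,L])$. Equation (1) is at most quadratic in $\Psi_x$, so it passes to the limit. ∎

## 7. Proofs of the corollaries

Equation (QLS) is (1) with
$$G(z)\xi\cdot\xi=|\xi|^2+2\kappa h'(|z|^2)^2(\operatorname{Re}\bar z\xi)^2,\qquad W(z)=F(|z|^2).$$
The eigenvalues of $G(z)$ are $1$ and $D(|z|)$. Moreover $G\Psi_x\cdot\Psi_x\ge D(|\Psi|)(\partial_x|\Psi|)^2$.

System (EK) is (1) on the annulus $\rho_-<|\Psi|^2<\rho_+$, with
$$\Psi=\sqrt\rho\,e^{i\varphi},\qquad v=\varphi_x,\qquad G=\tfrac12\rho\,d\varphi^2+\tfrac12K(\rho)\,d\rho^2,\qquad W=F(\rho).$$
Indeed, (1) becomes $\rho_t=\delta H/\delta\varphi$ and $\varphi_t=-\delta H/\delta\rho$. Conversely, a solution of (EK) determines $\varphi$ through the second equation and $\varphi(0,x)=\int_0^xv_0$. So uniqueness transfers to (EK).

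In every case of Corollary 3, $\nabla W(\Psi_0)\in L^2$. For $s\ge2$, the equation then bounds $|\Psi_t|$ by $C|\Psi-\Psi_0|$ plus a function in $L^\infty_tL^2_x$. Hence $\Psi-\Psi_0\in C_tH^s\cap C^1_tL^2$. The chain rule gives $\frac d{dt}H=2\int i\Psi_t\cdot\Psi_t=0$. For (QLS) we also have
$$(|\Psi|^2)_t+2\big(\operatorname{Im}\bar\Psi\Psi_x\big)_x=0,\tag{23}$$
so the mass $\|\Psi\|_2^2$ is conserved when $r_0=0$.

*Proof of Corollary 3.* Let $s\ge2$. By Theorem 1, it suffices to confine $\Psi$ to a compact subset of $\Omega$. Put $\mu=\sup_x|\Psi(t,x)|$.

(a) Since $|\Psi|\to r_0$ at both ends of the line,
$$H\ge2\int\sqrt{D(|\Psi|)F(|\Psi|^2)}\,\big|\partial_x|\Psi|\big|\,dx\ge4\int_{r_0}^\mu\sqrt{D(r)F(r^2)}\,dr.$$
Thus $\mu$ stays below a fixed number smaller than $R$.

(b) By Cauchy–Schwarz,
$$4\Theta(\mu)^2\le\|\Psi\|_2^2\int G\Psi_x\cdot\Psi_x\le\|\Psi_0\|_2^2\Big(H+\|\Psi_0\|_2^2\sup_{r\le\mu}f_+(r^2)\Big).$$
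Since $\Theta$ increases to infinity, the hypothesis on $f$ bounds $\mu$.

(c) While $\Psi$ takes values in a small fixed disc, $H+C\|\Psi\|_2^2\approx\|\Psi\|_{H^1}^2$ for large $C$. The Sobolev inequality and a continuity argument confine solutions with small $H^1$ data to that disc.

(d) For every $x$,
$$H\ge\int\sqrt{2KF}\,|\rho_x|\ge2\Big|\int_{\rho_*}^{\rho(t,x)}\sqrt{2KF}\,d\rho\Big|.$$
Thus $\rho$ stays in a compact subinterval of $(\rho_-,\rho_+)$.

Now let $s=1$. Mollifications $\Psi_0^n$ of $\Psi_0$ satisfy $\Psi^n_0-\Psi_0\to0$ in $H^1$ and $H(\Psi_0^n)\to H(\Psi_0)$. For large $n$, the estimates above give global smooth solutions with values in a common compact set and with $\Psi_x^n$ bounded in $L^\infty_tL^2_x$. Theorem 2 and a diagonal argument produce a global weak solution with datum $\Psi_0$. In case (d), $\rho^n_x$ and $v^n$ converge strongly in $L^2_{\rm loc}$, so the limit solves (EK).

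In cases (a) and (d), the energy inequality follows from weak lower semicontinuity and Fatou's lemma. In cases (b) and (c), (23) passes to the limit with integrable flux, so the limit conserves mass. Then $\Psi^n(t)\to\Psi(t)$ in $L^2$ and the potential energies converge. The energy inequality again follows from lower semicontinuity. ∎

*Proof of Corollary 4.* By the stability estimate, at each $t<T^*$ there is $z$ such that $|\Psi(t)|-|\phi(\cdot-z)|$ is small in $L^2$ and has bounded derivative in $L^2$. This difference is therefore small in $L^\infty$, uniformly in $t$. Since $|\phi|\le r_0$ and $D>0$ on a neighbourhood of $[0,r_0]$, the solution stays in a closed disc on which $G$ is positive definite. Theorem 1 gives $T^*=\infty$. ∎
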